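\documentclass{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{problem}[equation]{Problem}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}
\newtheorem{defn}[equation]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\OO}{\mathcal O}
\newcommand{\HH}{\mathcal H}
\newcommand{\DD}{\mathfrak D}
\newcommand{\Kbar}{\overline{K}}
\newcommand{\Rbar}{\overline{R}}
\newcommand{\At}{\widetilde{A}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Spf}{Spf}

\begin{document}
\title{On the Generic Fibres of Finite Flat Group Schemes}
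\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a necessary and sufficient condition for a finite Galois module over
a $p$-adic field $K$ to be the generic fibre of a finite flat group scheme,
with no restriction on $p$, on the ramification of $K$, or on the exponent of
the module. The condition is the integrality of certain Lagrange resolvents.
We use it to prove an optimal converse to Fontaine's ramification theorem, and
to extend Raynaud's theorem on simple modules to all tamely ramified modules.
As a further application, we show that finite flatness in a family cannot in
general be tested on classical points.
\end{abstract}
\maketitle

\section{Introduction}

In his study of group schemes of type $(p,\ldots,p)$, Raynaud \cite{Ray}
determined which simple Galois modules over a $p$-adic field are generic
fibres of finite flat group schemes. Fontaine \cite{Fon} later found a bound
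on wild ramification that every such generic fibre obeys. For a module that is
not simple, these restrictions are not sufficient. In this article we give a
condition that is both necessary and sufficient.

To state the problem, let $p$ be any prime, and let $K$ be a finite extension
of $\Q_p$ with uniformizer $\pi$ and absolute Galois group $G_K$. Normalize
the valuation $v$ of $\Kbar$ by $v(\pi)=1$, and put $e=v(p)$. A finite
$G_K$-module $V$ \emph{prolongs} if it is the module of $\Kbar$-points of a
finite flat commutative group scheme over $\OO_K$.

\begin{problem}\label{problem}
Characterize, in terms of the action of $G_K$, the finite modules that
prolong.
\end{problem}

A $p$-primary module prolongs exactly when it is a quotient of two lattices in
a crystalline representation with Hodge-Tate weights in $\{0,1\}$ (see
\cite[Th. 3.1.1]{BBM}, \cite{Bre}, \cite{Kis}). Problem \ref{problem} is
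therefore the first nontrivial crystalline case of the lifting question
discussed by Caruso and Liu in the last section of \cite{CL}. It was solved by
Tate and Oort \cite{TO} for modules of order $p$, by Raynaud
\cite[Th. 3.4.3]{Ray} for simple modules, and by Serre \cite[\S 2]{Ser87} for
two-dimensional mod $p$ representations of $G_{\Q_p}$ with cyclotomic
determinant. Abrashkin solved it for modules killed by $p$ when $e=1$
\cite{Abr87}, and for general $e$ and odd $p$ he related such modules to their
analogues in characteristic $p$ \cite{Abr10}. The classifications of Breuil
\cite{Bre} and Kisin \cite{Kis} convert the problem into a search for a
suitable lattice in a module with Frobenius. Our main theorem involves only
$V$ and its splitting field. We write $\DD_{L/K}$ for the different.

\begin{thm}\label{main}
Let $V$ be a finite $G_K$-module, let $L/K$ be a finite Galois extension that
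splits $V$, and write $\OO_L=\OO_K[\alpha]$. The following are equivalent.
\begin{enumerate}
\item The module $V$ prolongs.
\item For each $x\in V$ and each character $\lambda:V\to\Kbar^{\times}$, there
is a polynomial $P\in\OO_{\Kbar}[X]$ such that
$$\lambda(\sigma x)=P(\sigma\alpha)\quad\text{for all }\sigma\in\Gal(L/K).$$
\item For each such $x$ and $\lambda$, and each $a\in\DD_{L/K}^{-1}$,
$$\sum_{\sigma\in\Gal(L/K)}\sigma(a)\,\lambda(\sigma x)\in\OO_{\Kbar}.$$
\end{enumerate}
\end{thm}

In (2) one may reduce $P$ modulo the minimal polynomial of $\alpha$, so the
test consists of computing finitely many Lagrange interpolation polynomials.
Theorem \ref{general} is a more general statement. It holds over any Dedekind
domain of characteristic zero, allows $V$ to be noncommutative, and describes
the maximal prolongation.

The first application concerns ramification. Let $G_K^u$ be the upper
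ramification groups, numbered as in \cite{Ser79}. We say that a Galois module
or a Galois extension \emph{has breaks at most $c$} if $G_K^u$ acts trivially
on it for all $u>c$. Put
$$u_n=e\Big(n+\frac1{p-1}\Big)-1,\qquad
\tau_n=v(\zeta_{p^n}-1)=\frac{e}{p^{n-1}(p-1)}.$$

\begin{thm}[\cite{Fon}, Th. A]
If $V$ is killed by $p^n$ and prolongs, then $V$ has breaks at most $u_n$.
\end{thm}

Theorem \ref{main} determines how much of the converse is true.

\begin{thm}\label{converse}
Let $n\ge1$.
\begin{enumerate}
\item Let $L/K$ be a finite Galois extension. All finite
$(\Z/p^n)[\Gal(L/K)]$-modules prolong if and only if $v(\DD_{L/K})\le\tau_n$.
\item Every finite $G_K$-module killed by $p^n$ with breaks at most $\tau_n$
prolongs over some tamely ramified extension of $K$. This is false if $\tau_n$
is replaced by any larger number.
\item Every finite $G_K$-module killed by $p^n$ with breaks at most $u_n$
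prolongs over $K(\pi^{1/p^{2n-1}})$. This is false if $2n-1$ is replaced by
$2n-2$.
\end{enumerate}
\end{thm}

In particular, for modules killed by $p$, Fontaine's necessary condition over
$K$ is a sufficient condition over $K(\pi^{1/p})$. See \cite{Car} for related
comparisons between ramification and the heights of $\varphi$-modules.

Next we answer Problem \ref{problem} in closed form for tame modules. For
$r\in\Z_{(p)}\cap[0,1)$, let $\theta_r$ be the character of inertia that sends
$\sigma$ to the residue class of $\sigma(\pi^r)/\pi^r$. Each continuous
$\overline{\F}_p^{\times}$-valued character of inertia is $\theta_r$ for a
unique $r$.

\begin{thm}\label{tame}
Let $V$ be a finite $p$-primary $G_K$-module on which wild inertia acts
trivially. Then $V$ prolongs if and only if, for every $n\ge1$, every
character $\theta_r$ that occurs in
$(p^{n-1}V/p^nV)\otimes\overline{\F}_p$ satisfies $r\le\tau_n$.
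\end{thm}

When $pV=0$ this is a restatement of Raynaud's theorem. For a new case, let
$p$ be odd: the twist of $\Z/p^n$ by a ramified quadratic character prolongs
if and only if $2e\ge p^{n-1}(p-1)$.

Our last application uses the criterion over a ring with imperfect residue
field. Guo and Yang \cite[Th. 1.1]{GY} proved that a $\Z_p$-local system on a
rigid space with good reduction is crystalline if it is crystalline at every
classical point. The analogue for finite flat group schemes is false.

\begin{thm}\label{pointwise}
Suppose that $e\ge p$, and let $d>e/(p-1)$ be an integer. There is an
$\F_p$-local system on the closed unit polydisc of dimension $d$ over $K$
whose fibre at every classical point prolongs, but which is not the generic
fibre of a finite flat group scheme over any nonempty open formal subscheme of
$\Spf\OO_K\langle T_1,\ldots,T_d\rangle$.
\end{thm}

The paper is arranged as follows. In Section \ref{sec:hopf} we prove the
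general criterion. The argument is short and uses no classification of group
schemes. The dual of the maximal order is a coalgebra, so the algebra that it
generates is a Hopf order as soon as it is finite. Constructing Hopf orders
from generators goes back to Larson \cite{Lar}, and Cuadra and Meir \cite{CM}
use the integrality of characters as an obstruction to their existence. See
also Bruin \cite{Bru} for the description of a commutative group scheme by its
Cartier pairing. Section \ref{sec:comm} treats commutative groups and proves
Theorem \ref{main}. Section \ref{sec:ram} proves Theorem \ref{converse}, and
Section \ref{sec:calcs} contains the calculations for Theorems \ref{tame}
and~\ref{pointwise}.

\section{Hopf orders and the inverse different}\label{sec:hopf}

In this section $R$ is a Dedekind domain whose fraction field $K$ has
characteristic zero, and $\Rbar$ is its integral closure in $\Kbar$. A
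\emph{lattice} in a finite-dimensional $K$-vector space is a finitely
generated $R$-submodule that spans it. Lattices are projective.

\subsection{Functions on finite Galois sets}

Let $X$ be a finite set with a continuous action of $G_K$, and let $A_X$ be
the algebra of equivariant maps $X\to\Kbar$. It is the product of the fields
$K(x)$, one for each orbit, and $A_X\otimes_K\Kbar$ is the algebra of all maps
$X\to\Kbar$. The trace is $\Tr(a)=\sum_x a(x)$. Let $\At_X$ be the integral
closure of $R$ in $A_X$. Its dual lattice for the trace form is the inverse
different $\DD_X^{-1}$.

\begin{defn}
A function $F:X\to\Kbar$ is \emph{strongly integral} if it lies in
$\At_X\otimes_R\Rbar$.
\end{defn}

\begin{lemma}\label{si}
Let $F:X\to\Kbar$ be a function.
\begin{enumerate}
\item $F$ is strongly integral if and only if $\sum_x a(x)F(x)\in\Rbar$ for
all $a\in\DD_X^{-1}$.
\item The strongly integral functions form an $\Rbar$-algebra, and $F$ is
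strongly integral if and only if its restriction to each orbit is.
\item Let $f:X'\to X$ be equivariant. If $F$ is strongly integral, then so is
$F\circ f$. The converse holds when $f$ is surjective.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\At_X$ is projective,
$\At_X\otimes_R\Rbar=\Hom_R(\DD_X^{-1},\Rbar)$ inside $\Hom_K(A_X,\Kbar)$.
This is (1). Part (2) holds because $\At_X$ is a ring, and is the product of
the corresponding rings for the orbits. For (3), pullback carries $\At_X$ into
$\At_{X'}$. If $f$ is surjective, then $A_X\subset A_{X'}$ and
$\At_X=A_X\cap\At_{X'}$, so $\At_X$ is a direct summand of $\At_{X'}$. Hence
$(\At_{X'}\otimes\Rbar)\cap(A_X\otimes\Kbar)=\At_X\otimes\Rbar$.
\end{proof}

\subsection{The algebra generated by the inverse different}

Let $V$ be a finite group, possibly noncommutative, on which $G_K$ acts
continuously by automorphisms. Then $A=A_V$ is the Hopf algebra of the
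corresponding \'etale group scheme. Its dual Hopf algebra is
$H=\Kbar[V]^{G_K}$, where $G_K$ acts both on $\Kbar$ and on $V$. We have
$H\otimes_K\Kbar=\Kbar[V]$, and the map
$$A\longrightarrow H,\qquad a\longmapsto\widehat a=\sum_{x\in V}a(x)[x]$$
is a $K$-linear bijection satisfying $\langle\widehat a,b\rangle=\Tr(ab)$.

A \emph{Hopf order} in $A$ or $H$ is a lattice that is a Hopf algebra over $R$
under the induced operations. Finite flat group schemes over $R$ that prolong
$V$ correspond to Hopf orders in $A$. Passing to the dual lattice exchanges
Hopf orders in $A$ and in $H$.

Let $\Lambda=\{\widehat a: a\in\DD_V^{-1}\}$ be the lattice in $H$ dual to
$\At_V$, and let $\HH$ be the $R$-subalgebra of $H$ that it generates. Write
$\Delta$, $\varepsilon$, $S$ for the comultiplication, counit, and antipode of
$H$.

\begin{lemma}\label{bialg}
We have $1\in\Lambda$, and
$$\Delta(\HH)\subset\HH\otimes_R\HH,\qquad\varepsilon(\HH)\subset R,\qquad
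S(\HH)\subset\HH.$$
\end{lemma}

\begin{proof}
Evaluation at the identity of $V$ maps $\At_V$ into $\Rbar\cap K=R$, so
$1\in\Lambda$. The lattice $\At_V$ is closed under multiplication, contains
$1$, and is stable under the antipode of $A$, which is an algebra
automorphism. The duals of these three statements are
$$\Delta(\Lambda)\subset\Lambda\otimes_R\Lambda,\qquad
\varepsilon(\Lambda)\subset R,\qquad S(\Lambda)\subset\Lambda.$$
As $\HH$ is flat over $R$, the product $\HH\otimes_R\HH$ is a subalgebra of
$H\otimes_KH$. The lemma follows because $\Delta$ and $\varepsilon$ are
algebra homomorphisms and $S$ is an antihomomorphism.
\end{proof}

\begin{thm}\label{general}
The following are equivalent.
\begin{enumerate}
\item The group $V$ prolongs to a finite flat group scheme over $R$.
\item The $R$-module $\HH$ is finitely generated.
\item For each irreducible character $\chi$ of $V$ over $\Kbar$, each $m\ge1$,
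and all $a_1,\ldots,a_m\in\DD_V^{-1}$,
$$\sum_{x_1,\ldots,x_m\in V}a_1(x_1)\cdots a_m(x_m)\,\chi(x_1\cdots x_m)
\in\Rbar.$$
\end{enumerate}
When they hold, the lattice dual to $\HH$ is the affine algebra of the maximal
prolongation of $V$.
\end{thm}

\begin{proof}
A Hopf order $\mathcal A\subset A$ is finite over $R$, so it lies in $\At_V$.
Its dual lattice is then a subalgebra of $H$ that contains $\Lambda$, and
hence contains $\HH$. Thus (1) implies (2). Conversely, if (2) holds, then
$\HH$ is a Hopf order by Lemma \ref{bialg}. Its dual is a Hopf order in $A$,
and it contains every $\mathcal A$ as above. This proves (1) and the final
assertion.

The sum in (3) is the trace of $\widehat a_1\cdots\widehat a_m$ in the
representation with character $\chi$. Under (2), this element is integral over
$R$, so its eigenvalues and its trace lie in $\Rbar$.

Finally, assume (3). The regular character
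$\chi_{\mathrm{reg}}=\sum_\chi\chi(1)\chi$ gives the trace of left
multiplication on $H$, so it is $K$-valued there. The form
$$(h,h')\longmapsto\chi_{\mathrm{reg}}(hh')=|V|\sum_x h_xh'_{x^{-1}}$$
on $H$ is nondegenerate. Let $\Lambda^{\#}$ be the lattice dual to $\Lambda$
for this form. By (3) we have $\chi_{\mathrm{reg}}(\HH)\subset\Rbar\cap K=R$.
Since $\HH\Lambda\subset\HH$, it follows that $\HH\subset\Lambda^{\#}$, which
gives (2).
\end{proof}

\begin{remark}
The test is finite even when $V$ is noncommutative. After finitely many steps,
the chain $\Lambda\subset\Lambda^2\subset\cdots$ either becomes stationary, and
$V$ prolongs, or leaves $\Lambda^{\#}$, and $V$ does not.
\end{remark}

\section{Commutative group schemes}\label{sec:comm}

Here we specialize Theorem \ref{general} to Galois modules. Recall that the
modules that prolong are closed under finite direct sums, submodules, and
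quotients \cite[Sec. 2.1]{Ray}.

\subsection{Characters}

We keep the Dedekind domain $R$ of Section \ref{sec:hopf}.

\begin{thm}\label{comm}
Let $V$ be a finite $G_K$-module, and let $X\subset V$ be a $G_K$-stable
subset that generates $V$ as a group. Then $V$ prolongs if and only if
$\lambda|_X$ is strongly integral for every character
$\lambda:V\to\Kbar^{\times}$. It suffices to check this for generators of the
character group.
\end{thm}

\begin{proof}
For $\chi=\lambda$, the sum in Theorem \ref{general}(3) is
$\prod_i\sum_x a_i(x)\lambda(x)$. So it is enough to take $m=1$, and by Lemma
\ref{si}(1), $V$ prolongs if and only if every $\lambda$ is strongly integral
on $V$. This implies the condition on $X$.

Conversely, suppose that $\lambda|_X$ is strongly integral. For large $k$, the
sum map $(X\cup\{0\})^k\to V$ is surjective. The pullback of $\lambda$ is
$\prod_i\lambda(x_i)$, which is strongly integral by Lemma \ref{si}(2) and
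(3). By Lemma \ref{si}(3), $\lambda$ is strongly integral on $V$. The last
assertion follows from Lemma \ref{si}(2).
\end{proof}

\begin{prop}\label{perm}
Let $X$ be a finite $G_K$-set, and let $\zeta$ be a primitive $p^n$th root of
unity. The permutation module $(\Z/p^n)[X]$ prolongs if and only if
$(\zeta-1)a(x)\in\Rbar$ for all $a\in\DD_X^{-1}$ and $x\in X$.
\end{prop}

\begin{proof}
The restrictions to $X$ of the characters of $(\Z/p^n)[X]$ are all the
functions $\lambda:X\to\mu_{p^n}$. For $a\in\DD_X^{-1}$ we have $\Tr(a)\in R$
and
$$\sum_xa(x)\lambda(x)=\Tr(a)+\sum_xa(x)(\lambda(x)-1).$$
Since $\zeta-1$ divides each $\lambda(x)-1$, the condition is sufficient. To
see that it is necessary, take $\lambda$ equal to $\zeta$ at one point and to
$1$ elsewhere.
\end{proof}

\subsection{The criterion over a $p$-adic field}

From now on $K$ is a finite extension of $\Q_p$, and $R=\OO_K$ unless we say
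otherwise.

\begin{proof}[Proof of Theorem \ref{main}]
Regard $\Gamma=\Gal(L/K)$ as the $G_K$-set of $K$-embeddings $L\to\Kbar$. Then
$A_\Gamma=L$ and $\At_\Gamma=\OO_K[\alpha]$, so the strongly integral
functions on $\Gamma$ are those of the form $\sigma\mapsto P(\sigma\alpha)$
with $P\in\OO_{\Kbar}[X]$. The map $\sigma\mapsto\sigma x$ sends $\Gamma$ onto
the orbit of $x$. Hence (1) and (2) are equivalent by Theorem \ref{comm} and
Lemma \ref{si}(2) and (3). Conditions (2) and (3) are equivalent by Lemma
\ref{si}(1).
\end{proof}

\begin{cor}\label{conv1}
Part (1) of Theorem \ref{converse} holds. Both of its conditions are
equivalent to the assertion that $(\Z/p^n)[\Gal(L/K)]$ prolongs.
\end{cor}

\begin{proof}
Every finite module is a quotient of a free one. Apply Proposition \ref{perm}
with $X=\Gal(L/K)$.
\end{proof}

\begin{example}\label{kummer}
We recover the distinction between peu and tr\`es ramifi\'e classes. Let $V$
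be the extension of $\Z/p^n$ by $\mu_{p^n}$ with Kummer class
$q\in K^{\times}$, where $0\le v(q)<p^n$. The fibre $X$ of $V$ above $1$ is the
set of $p^n$th roots of $q$, and it generates $V$. Fix $y_0\in X$. On $X$, the
characters of $V$ are generated by constants and by $y\mapsto y/y_0$. The
function $y$ lies in $\At_X$ but not in $\pi\At_X$, so it is part of an
$\OO_K$-basis. Hence $y/y_0$ is strongly integral if and only if $y_0$ is a
unit, and $V$ prolongs if and only if $v(q)=0$.
\end{example}

\begin{cor}
An abelian variety $B/K$ has good reduction if and only if, for every $n$ and
every $y\in B^{\vee}[p^n](\Kbar)$, the Weil pairing
$x\mapsto\langle x,y\rangle$ is a strongly integral function on
$B[p^n](\Kbar)$.
\end{cor}

\begin{proof}
By Theorem \ref{comm}, the condition says that each $B[p^n]$ prolongs. This
holds if and only if $B[p^\infty]$ extends to a $p$-divisible group over
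$\OO_K$ \cite[Prop. 2.3.1]{Ray}, which is equivalent to good reduction
\cite[\S 5]{Gro}.
\end{proof}

\section{Ramification}\label{sec:ram}

In this section we translate Corollary \ref{conv1} into statements about
breaks, and so complete the proof of Theorem \ref{converse}.

\subsection{Differents and breaks}

We use two standard facts (see \cite[Ch. IV]{Ser79} and
\cite[Sec. 1.1]{Win}). If $L/K$ is Galois with group $\Gamma$, then
\begin{equation}\label{diff}
v(\DD_{L/K})=\int_{-1}^{\infty}\Big(1-\frac1{|\Gamma^u|}\Big)\,du .
\end{equation}
If $K'/K$ is any finite extension, with Herbrand function $\psi_{K'/K}$, then
\begin{equation}\label{herbrand}
G_{K'}\cap G_K^u=G_{K'}^{\psi_{K'/K}(u)}\qquad(u\ge0).
\end{equation}
The Herbrand functions are continuous, strictly increasing, and transitive in
towers, and $\psi_{K'/K}(u)\ge u$. If $K'/K$ is tame with ramification index
$N$, then $\psi_{K'/K}(u)=Nu$, and $G_K^u=G_{K'}^{Nu}$ for $u>0$.

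\begin{lemma}\label{large}
Suppose that $0<u<c$ or that $u=c=0$. There are finite Galois extensions $L/K$
with breaks at most $c$ for which $\Gal(L/K)^u$ has arbitrarily large order.
\end{lemma}

\begin{proof}
For $N$ prime to $p$, put $K'=K(\mu_N,\pi^{1/N})$. If $c=0$, take $L=K'$.
Otherwise let $m=\lfloor Nc\rfloor$, and let $U^i$ be the unit filtration of
$K'$. Local class field theory gives a finite abelian extension $M/K'$ with
inertia group $U^0/U^{m+1}$, in which the image of $G_{K'}^w$ is that of
$U^{\lceil w\rceil}$. Let $L$ be the Galois closure of $M/K$. For $w>c$, the
normal subgroup $G_K^w=G_{K'}^{Nw}$ acts trivially on $M$, hence on $L$. The
image of $G_K^u$ has order at least $p^{m+1-\lceil Nu\rceil}$, which tends to
infinity with $N$.
\end{proof}

\begin{thm}\label{sharp}
Let $c\ge0$, and let $K'/K$ be a finite extension. The following are
equivalent.
\begin{enumerate}
\item Every finite $G_K$-module killed by $p^n$ with breaks at most $c$
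prolongs over $K'$.
\item $\psi_{K'/K}(c)+1\le e(K'/K)\,\tau_n$.
\end{enumerate}
\end{thm}

\begin{proof}
Write $\psi=\psi_{K'/K}$, and let $v'$ be the normalized valuation of $K'$, so
that the right-hand side of (2) is $v'(\zeta_{p^n}-1)$. Let $L/K$ be Galois
with breaks at most $c$. By \eqref{herbrand}, $LK'/K'$ has breaks at most
$\psi(c)$, and so $v'(\DD_{LK'/K'})\le\psi(c)+1$ by \eqref{diff}. Thus (2)
implies (1), by Corollary \ref{conv1} over $K'$.

Assume (1), and take $u$ and $L$ as in Lemma \ref{large}. Put
$\Gamma=\Gal(L/K)$ and $\Gamma'=\Gal(LK'/K')$. The module $(\Z/p^n)[\Gamma]$
prolongs over $K'$ and is free over $(\Z/p^n)[\Gamma']$. By \eqref{herbrand},
$(\Gamma')^{\psi(u)}$ has index at most $[K':K]$ in $\Gamma^u$. Corollary
\ref{conv1} and \eqref{diff} now give
$$e(K'/K)\,\tau_n\ge v'(\DD_{LK'/K'})\ge
(\psi(u)+1)\Big(1-\frac{[K':K]}{|\Gamma^u|}\Big).$$
Let $|\Gamma^u|$ tend to infinity, and then let $u$ tend to $c$.
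\end{proof}

\begin{prop}
Part (2) of Theorem \ref{converse} holds.
\end{prop}

\begin{proof}
For $L/K$ Galois with group $\Gamma$, put
$\delta=\int_0^\infty(1-|\Gamma^u|^{-1})\,du$. If $K'/K$ is tame with
ramification index $N$ and normalized valuation $v'$, then \eqref{diff} gives
$$N\delta\le v'(\DD_{LK'/K'})<N\delta+1.$$
If $L$ has breaks at most $\tau_n$, then $\delta<\tau_n$. So
$N\delta+1\le N\tau_n$ for large $N$, and Corollary \ref{conv1} applies over
$K'$. If $c>\tau_n$, then Lemma \ref{large} with $\tau_n<u<c$ gives an $L$
with breaks at most $c$ and $\delta>\tau_n$. For this $L$, the module
$(\Z/p^n)[\Gamma]$ prolongs over no tame extension.
\end{proof}

\subsection{The Kummer tower}

Let $K_j=K(\pi^{1/p^j})$, for a compatible choice of roots.

\begin{lemma}\label{tower}
If $m\ge n-1$, then $\psi_{K_m/K}(u_n)=\dfrac{ep^n}{p-1}-p^{n-1}$.
\end{lemma}

\begin{proof}
The extension $F=K_{j-1}(\mu_p)$ of $K_{j-1}$ is tame; let $N$ be its
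ramification index. The field $K_jF$ is generated over $F$ by a $p$th root of
an element of valuation prime to $p$, and so also by a $p$th root $y$ of a
uniformizer. The unique break of $K_jF/F$ is the normalized valuation of
$\sigma(y)/y-1=\zeta_p-1$ in $K_jF$, namely $Nep^j/(p-1)$. Transitivity gives
$\psi_{K_jF/F}(Nx)=N\psi_{K_j/K_{j-1}}(x)$, whence
$$\psi_{K_j/K_{j-1}}(x)=
\begin{cases}x&\text{if }0\le x\le ep^j/(p-1),\\
px-ep^j&\text{if }x\ge ep^j/(p-1).\end{cases}$$
Put $x_j=p^j\big(e(n-j+\frac1{p-1})-1\big)$, so that $x_0=u_n$. For
$1\le j\le n-1$ we have
$$x_{j-1}-\frac{ep^j}{p-1}=p^{j-1}\big(e(n-j)-1\big)\ge0,\qquad
px_{j-1}-ep^j=x_j.$$
Therefore $\psi_{K_{n-1}/K}(u_n)=x_{n-1}=ep^n/(p-1)-p^{n-1}$. This number is
fixed by $\psi_{K_j/K_{j-1}}$ for all $j\ge n$.
\end{proof}

\begin{cor}
Part (3) of Theorem \ref{converse} holds.
\end{cor}

\begin{proof}
Let $m\ge n-1$. By Theorem \ref{sharp} and Lemma \ref{tower}, the modules in
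question all prolong over $K_m$ if and only if
$$\frac{ep^n}{p-1}-p^{n-1}+1\le\frac{ep^{m-n+1}}{p-1}.$$
This is true for $m=2n-1$. For $m=2n-2$ it reads $(e-1)p^{n-1}+1\le0$, which
is false.
\end{proof}

\begin{remark}
Since $u_1+1=p\tau_1$ and $\psi_{K'/K}(u_1)\ge u_1$, Theorem \ref{sharp} also
shows that when $n=1$, no extension of ramification index less than $p$ can
replace $K(\pi^{1/p})$.
\end{remark}

\begin{remark}
A finite flat commutative group scheme over a local ring embeds in an abelian
scheme \cite[Th. 3.1.1]{BBM}. Hence every finite Galois extension of $K$ with
breaks at most $u_n$ lies in the $p^n$-division field of an abelian variety
with good reduction over $K_{2n-1}$. Our optimality statements are about
modules, not fields. We do not determine which extensions lie in such division
fields over $K$ itself.
\end{remark}

A small different also suffices for noncommutative groups.

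\begin{prop}
Let $V$ be a nontrivial finite $p$-group with an action of $\Gal(L/K)$.
Suppose that the $\ell$th power of the augmentation ideal of $\F_p[V]$ is
zero. If $(\ell-1)v(\DD_{L/K})\le e$, then $V$ prolongs.
\end{prop}

\begin{proof}
Let $I$ be the augmentation ideal of $\OO_L[V]$, and put $J=\DD_{L/K}^{-1}I$.
We have $I^\ell\subset I\cap p\OO_L[V]=pI$, so the hypothesis gives
$J^\ell\subset J$. Hence $\OO_L+J+\cdots+J^{\ell-1}$ is a ring, finite over
$\OO_K$. It contains $\widehat a=\Tr(a)+\sum_xa(x)([x]-1)$ for each
$a\in\DD_V^{-1}$, and so it contains $\HH$. Apply Theorem \ref{general}.
\end{proof}

\section{Some calculations}\label{sec:calcs}

We now apply the criterion to the modules of Theorems \ref{tame} and
\ref{pointwise}.

\subsection{Tamely ramified modules}

Let $q=p^f>2$ and $N=q-1$, and suppose that $\mu_N\subset K$. Put
$W=\Z_p[\mu_N]$ and $L=K(\varpi)$, where $\varpi^N=\pi$. Identify
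$\Gamma=\Gal(L/K)$ with $\mu_N$ by $\sigma\mapsto t=\sigma(\varpi)/\varpi$.
Since $\OO_L=\OO_K[\varpi]$, the strongly integral functions on $\Gamma$ have
the $\OO_{\Kbar}$-basis $(\varpi t)^j$, $0\le j<N$. Writing
$\langle\cdot\rangle$ for the fractional part, we find for $\beta\in\Kbar$ and
$j\in\Z$ that
\begin{equation}\label{monomial}
t\mapsto\beta t^j\ \text{is strongly integral}\iff
v(\beta)\ge\langle j/N\rangle .
\end{equation}

\begin{prop}\label{rankone}
Let $M_{n,b}$ be the module $W/p^n$, on which $t\in\Gamma$ acts as
multiplication by $t^b$. Then $M_{n,b}$ prolongs if and only if
$\langle p^ib/N\rangle\le\tau_n$ for $0\le i<f$.
\end{prop}

\begin{proof}
Let $\zeta$ be a primitive $p^n$th root of unity, and let $\Tr$ denote the
trace from $W$ to $\Z_p$. For $s\in\mu_N$ we have
$\Tr(s)=\sum_{i<f}s^{p^i}$. Put $\Phi(s)=\zeta^{\Tr(s)}$. The image of $\mu_N$
is a stable generating subset of $M_{n,b}$, and the character group is
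generated by the characters $z\mapsto\zeta^{\Tr(yz)}$ with $y\in\mu_N$. By
Theorem \ref{comm} and Lemma \ref{si}, $M_{n,b}$ prolongs if and only if the
functions
$$F_y(t)=\Phi(yt^b),\qquad y\in\mu_N,$$
are strongly integral on $\Gamma$.

Suppose that they are. Write $\Phi(s)=\sum_{j\in\Z/N}\Phi_js^j$. We have
$$\Phi(s)\equiv1+(\zeta-1)\sum_{i<f}s^{p^i}\pmod{(\zeta-1)^2}.$$
The exponents $0,1,p,\ldots,p^{f-1}$ are distinct modulo $N$, and $N$ is a
unit, so $v(\Phi_{p^i})=\tau_n$. The function
$$\frac1N\sum_{y\in\mu_N}y^{-p^i}F_y(t)=\Phi_{p^i}\,t^{p^ib}$$
is strongly integral, and \eqref{monomial} gives
$\langle p^ib/N\rangle\le\tau_n$.

For the converse we use Dwork's splitting function, in the form found in
\cite{LW}. Let $E(T)=\exp\big(\sum_{k\ge0}T^{p^k}/p^k\big)\in
1+T+T^2\Z_p[[T]]$ be the Artin-Hasse series. Taking logarithms shows that
$$\prod_{i<f}E(Ts^{p^i})=E(T)^{\Tr(s)}\qquad(s\in\mu_N)$$
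in $W[[T]]$. Since $E(T)-1$ is invertible under composition, there is a
$\gamma\in\Z_p[\zeta]$ with $v(\gamma)=\tau_n$ and $E(\gamma)=\zeta$. Hence
$$F_y(t)=\prod_{i<f}E(g_i(t)),\qquad g_i(t)=\gamma\,y^{p^i}t^{p^ib}.$$
Let $C$ be the $\OO_{L(\zeta)}$-span of the functions $(\varpi t)^j$. It is a
ring, and it is a lattice in the space of maps $\Gamma\to L(\zeta)$, so it is
closed there. If $\langle p^ib/N\rangle\le\tau_n$ for all $i$, then each $g_i$
lies in $C$. The partial sums of $E(g_i)$ then lie in $C$ and converge at each
point of $\Gamma$. Therefore $F_y\in C$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tame}]
The formation of $\At_V$, and so of $\Lambda$ and $\HH$, commutes with finite
unramified extensions of $K$. By Theorem \ref{general} and faithful flatness,
such an extension does not affect whether $V$ prolongs. We may therefore
assume that $\mu_N\subset K$ and that $V$ is split by $L=K(\varpi)$, for some
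$N=q-1$ as above.

The module $V\otimes_{\Z_p}W$, with trivial action on $W$, is a sum of $f$
copies of $V$. Since $|\Gamma|$ is prime to $p$, it is also a direct sum of
modules $M_{m,b}$. Thus $V$ prolongs if and only if each of these summands
does. The characters in $(p^{n-1}V/p^nV)\otimes\overline{\F}_p$ are the
$\theta_{\langle b/N\rangle}$ for the summands with $m\ge n$, and this set of
characters is stable under $p$th powers. As $\tau_n$ decreases with $n$, the
theorem follows from Proposition \ref{rankone}.
\end{proof}

\subsection{A family of Galois modules}

Suppose that $e\ge p$ and $d>e/(p-1)$, and let $k$ be the residue field of
$K$. Put $B=\OO_K\langle T_1,\ldots,T_d\rangle$ and
$$B'=B[Y_1,\ldots,Y_d]/(Y_i^p-\pi Y_i-T_i)_{1\le i\le d}.$$
Since $\pi^2$ divides $p$, each derivative $pY_i^{p-1}-\pi$ is $\pi$ times a
unit of $B'$. Hence $B'[1/p]$ is finite \'etale over $B[1/p]$. Let $\mathbb L$
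be the associated permutation local system with coefficients in $\F_p$.

\begin{prop}
The local system $\mathbb L$ is not the generic fibre of a finite flat group
scheme over any nonempty open formal subscheme of $\Spf B$.
\end{prop}

\begin{proof}
Let $R$ be the completion of the discrete valuation ring $B_{(\pi)}$. Such a
group scheme would give, by base change, a prolongation over $R$ of the
permutation module attached to $R'=B'\otimes_BR$. The ring
$R'/\pi=k(Y_1,\ldots,Y_d)$ is a field, so $R'$ is a discrete valuation ring.
The same holds for each ring obtained by adjoining some of the $Y_i$ to $R$.
Each step in this tower is monogenic with different $(\pi)$, so $R'/R$ has
different $(\pi^d)$. As $\pi^d$ does not divide $\zeta_p-1$, Proposition
\ref{perm} shows that no prolongation exists.
\end{proof}

\begin{prop}
The fibre of $\mathbb L$ at each classical point prolongs.
\end{prop}

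\begin{proof}
Let the point have residue field $F$, finite over $K$, and coordinates
$t_i\in\OO_F$. Let $w$ be the normalized valuation of $\pi$ in $F$, and put
$c=pw/(p-1)-1>0$. We claim that for $u>c$, the group $G_F^u$ acts trivially on
the roots of each polynomial $P_i=Y^p-\pi Y-t_i$.

This is clear if wild inertia acts trivially. Otherwise the image of wild
inertia is generated by a $p$-cycle, so $P_i$ is irreducible, and there is a
$b>0$ such that $G_F^u$ acts transitively on the roots for $u\le b$ and
trivially for $u>b$. The permutation representation then has Artin conductor
$(p-1)(b+1)$. This conductor is the valuation of the discriminant of the field
$F[Y]/(P_i)$ over $F$ \cite[Ch. VI]{Ser79}. It is therefore at most the
valuation of the discriminant of $P_i$, which is $pw$. So $b\le c$, and the
claim follows.

Thus the fibre is a $G_F$-module killed by $p$ with breaks at most $c$. The
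absolute ramification index of $F$ is $ew$, and $c+1\le ew/(p-1)$ because
$e\ge p$. Now apply Theorem \ref{sharp} to the trivial extension of $F$.
\end{proof}

These two propositions prove Theorem \ref{pointwise}.

\end{document}
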